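# A large-data Strichartz estimate for defocusing wave equations in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-energy solution of $u_{tt}-\Delta u+|u|^{q-1}u=0$ on $\mathbb R^{1+3}$, $3\le q\le5$, satisfies the linear Strichartz bound $\|u\|_{L^8}\le CE^{1/2}$ with an absolute constant. No smallness, symmetry or decay is assumed. For $q=5$ the best previous bound was exponential in a power of the energy, and our estimate proves Tao's conjecture that a polynomial bound holds. We also prove global regularity, without symmetry, for a logarithmically supercritical equation. The proof is an induction on the Lorentz-invariant mass $(E^2-|P|^2)^{1/2}$.

## 1. Introduction

Write $\Box=\partial_t^2-\Delta$. We consider real solutions of
$$\Box u+F'(u)=0\quad\text{on }\mathbb R^{1+3},\tag{1.1}$$
with conserved energy and momentum
$$E=\int \tfrac12u_t^2+\tfrac12|\nabla u|^2+F(u)\,dx,\qquad P=-\int u_t\nabla u\,dx .$$

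### Previous results

For the energy-critical equations $F=\pm u^6/6$, scattering is governed by the norm $L^8(\mathbb R^{1+3})$. How large can this norm be at a given energy? In the focusing case, Duyckaerts and Merle [DM] showed that the supremum of $\int u^8$ diverges logarithmically at the ground state threshold. In the defocusing case there is no threshold, and the question concerns $E\to\infty$.

Bahouri–Gérard [BG] and Nakanishi [N] proved that the defocusing norm is bounded by a function of $E$. The best explicit estimate is due to Tao [T1]:
$$\|u\|_{L^4_tL^{12}_x}+\|u\|_{L^8}\le C(1+E)^{CE^{105/2}}.$$
Dodson [D] obtained another exponential bound under additional a priori assumptions. For radial solutions, Ginibre, Soffer and Velo [GSV] proved $\|u\|_{L^8}\lesssim E^{1/4}$. Tao [T1, §1] identified three independent sources of exponential loss in the nonradial argument, and tentatively conjectured that a polynomial bound nevertheless holds.

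For subcritical powers, the global spacetime bounds known to me for large nonradial solutions either carry a Morawetz weight or require decay of the data; see [Sh, Y].

For slightly supercritical equations, Tao [T2] proved global regularity for $F'(u)=u^5\log(2+u^2)$ with radial data. Without symmetry, the best result for all smooth data is Roy's [R], for $F'(u)=u^5(\log\log(10+u^2))^c$ with $c<8/225$.

### New results

Call an even function $F\in C^\infty(\mathbb R)$ *admissible* if
$$0\le4F(s)\le sF'(s)\tag{1.2}$$
and (1.1) has a global smooth solution for all $C_c^\infty$ data. We call these solutions *classical*.

**Theorem 1.** *There is an absolute constant $C$ such that, for $3\le q\le5$, every finite-energy solution of $\Box u+|u|^{q-1}u=0$ satisfies*
$$\|u\|_{L^8(\mathbb R^{1+3})}\le C\,(E^2-|P|^2)^{1/4}\le CE^{1/2}.\tag{1.3}$$
*The same bound holds for classical solutions of (1.1) whenever $F$ is admissible and*
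$$sF'(s)\le 6F(s).\tag{1.4}$$

**Corollary 2.** *For $q=5$, $\|u\|_{L^4_tL^{12}_x}\le C(E^{1/2}+E^{5/2})$. Classical solutions also satisfy*
$$\sup_t\|\nabla\nabla_{t,x}u(t)\|_2\le Ce^{CE^8}\|\nabla\nabla_{t,x}u(0)\|_2 .$$

Without (1.4) we still obtain a polynomial bound.

**Theorem 3.** *There are absolute constants $C,\gamma$ such that, if $F$ is admissible and $|F'(s)|\le\lambda|s|^5$, then classical solutions satisfy*
$$\|u\|_{L^8}^8\le C(1+\lambda E^2)^\gamma E^4 .$$

**Theorem 4.** *Let $0<c<1/(4+\gamma)$. The equation*
$$\Box u+u^5\log^c(2+u^2)=0$$
*has a global smooth solution for all smooth data. For compactly supported data the solution is bounded and scatters in $\dot H^1\times L^2$.*

The constants in Theorem 3 are effective. The constant in Theorem 1 comes from a compactness argument.

Some power of $E$ is necessary in (1.3) when $q=5$. Take data $(a\psi,0)$ with $\psi\in C_c^\infty$ equal to $1$ on $B(0,2)$, and let $a\to\infty$. For $|t|+|x|<2$ the solution is $a\,y(a^2t)$, where $y$ is a nonzero periodic solution of $y''+y^5=0$. Hence $\|u\|_{L^8}\gtrsim a\approx E^{1/6}$. The optimal large-energy exponent thus lies in $[1/6,1/2]$. We do not determine it.

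### The method

The quantities $\int u^8$ and $m=(E^2-|P|^2)^{1/2}$ are Lorentz invariant. We cover spacetime by regions on which $u$ agrees with solutions of smaller mass $m_i$, and we control $\sum m_i^4$.

We start from the smallest ball that ever contains almost all the energy. Long afterwards, the solution is nearly outgoing. A small piece of an outgoing wave may carry much energy, but its energy-momentum vector is nearly null, so its mass is small (§3). What remains is a bounded region, the *core*. A crude cover of the core reduces the mass by a fixed factor, which proves Theorem 3 (§4).

For Theorem 1 we must cover the core without loss when the nonlinearity is strong. In that limit the stress-energy tensor becomes positive semidefinite, and two inequalities for its point masses give the cover (§5).

Induction on energy is due to Bourgain [B], and a smallest concentration ball is used in [T1]. Kenig and Merle [KM] used Lorentz transformations to remove the momentum. The identities (3.1) underlie Shen's inward/outward energy theory [Sh] and the $r^p$ method [DR]. In §5 we use an interaction Morawetz functional, as in [CKSTT] and, for waves, [D]. The viewpoint of that section was suggested by Serre's work on positive divergence-free tensors [Se].

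## 2. Preliminaries

Implicit constants are absolute. In particular, they do not depend on $F$.

### Standard facts

Global smooth solutions exist for $F=s^6/6$ [G], and for smooth even $F\ge0$ with $|F''(s)|\le C_F(1+|s|^{q-1})$, $q<5$ [J].

For the pure power $q<5$, finite-energy weak solutions exist globally and are unique [GV1]. For $q=5$, "finite-energy solution" means the global solution in $L^5_{t,\rm loc}L^{10}_x$, which depends continuously on the data [SS].

We use the Strichartz estimate [GV2]: on any time interval containing $t_0$,
$$\|\nabla_{t,x}v\|_{L^\infty L^2}+\|v\|_{L^4L^{12}}+\|v\|_{L^5L^{10}}+\|v\|_{L^8}\lesssim\|\nabla_{t,x}v(t_0)\|_2+\|\Box v\|_{L^1L^2}.\tag{2.1}$$
We also use Hardy's inequality $\int_{|x|>R}f^2/|x|^2\le4\int_{|x|>R}|\nabla f|^2$, valid for $R\ge0$.

In §§2–5, $F$ is admissible and all solutions are classical.

### Mass

For $V=(V^0,V')\in\mathbb R^{1+3}$, let $\langle V,W\rangle=V^0W^0-V'\cdot W'$ and $\mathcal C=\{V^0\ge|V'|\}$. Write $V\preceq W$ if $W-V\in\mathcal C$. On $\mathcal C$, the function
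$$\mathfrak m(V)=\langle V,V\rangle^{1/2}=\inf_{|\xi|<1}\frac{V^0-\xi\cdot V'}{\sqrt{1-|\xi|^2}}\tag{2.2}$$
is continuous, and nondecreasing for $\preceq$.

Define
$$e=\tfrac12u_t^2+\tfrac12|\nabla u|^2+F(u),\qquad p=-u_t\nabla u,$$
$$\Sigma=\nabla u\otimes\nabla u+\big(\tfrac12u_t^2-\tfrac12|\nabla u|^2-F(u)\big)\mathrm{Id}.$$
These satisfy
$$\partial_te+\operatorname{div}p=0,\qquad\partial_tp+\operatorname{div}\Sigma=0.\tag{2.3}$$
Put $\rho_V=V^0e-V'\cdot p$ and $j_V=V^0p-\Sigma V'$. Since $F\ge0$, the dominant energy condition holds:
$$|j_V|\le\rho_V\qquad(V\in\mathcal C).\tag{2.4}$$

The *mass* of $u$ is $m(u)=\mathfrak m(E,P)$. For $|\xi|=1$,
$$e-\xi\cdot p=\tfrac12|\nabla u+u_t\xi|^2+F(u).\tag{2.5}$$
Since $u$ has compact spatial support, this shows that $m(u)>0$ unless $u=0$. Also
$$m(u)^2\le2E\,(E-\xi\cdot P).\tag{2.6}$$

Lorentz transformations preserve classical solutions and $\int u^8$. By (2.3), $(E,P)$ transforms as a vector. Every nonzero solution therefore has a *rest frame*, in which $P=0$ and $E=m(u)$.

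### Covers

A *cover* of a set $\Omega\subset\mathbb R^{1+3}$ for $u$ is a countable family of solutions $v_i$ of the same equation such that, at each point of $\Omega$, some $v_i$ equals $u$. Its *cost* is $\sum m(v_i)^4$.

For fixed $F$ and $b\ge0$, define
$$\varphi_b(M)=\sup\Big\{m(u)^{-4}\int_{\{|u|>b\}}u^8\,dx\,dt:\ 0<m(u)\le M\Big\}\in[0,\infty].$$
If all masses in a cover of $\Omega$ are at most $M$, then
$$\int_{\Omega\cap\{|u|>b\}}u^8\le\varphi_b(M)\sum_i m(v_i)^4.\tag{2.7}$$

Our covers consist of *localizations*. These are solutions $v$ with data $(\chi u,\chi u_t)$ at some time $s$, where $0\le\chi\le1$ is smooth. If $\chi=1$ on $B(y,r)$, finite propagation speed gives $v=u$ on the diamond
$$D((s,y),r)=\{|t-s|+|x-y|<r\}.$$
For $|\xi|\le1$,
$$\big(E(v)-\xi\cdot P(v)\big)^{1/2}\le\Big(\int_{\operatorname{supp}\chi}(e-\xi\cdot p)(s)\,dx\Big)^{1/2}+\|u(s)\nabla\chi\|_2.\tag{2.8}$$
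Indeed, $F(\chi u)\le F(u)$, and the remaining part of $e-\xi\cdot p$ is a nonnegative quadratic form in $\nabla_{t,x}u$, so the triangle inequality applies.

### Normalization

The rescaling
$$\tilde u(t,x)=a\,u(Rt,Rx),\qquad\tilde F(s)=a^2R^2F(s/a)\tag{2.9}$$
preserves admissibility and (1.4). It multiplies energies and masses by $a^2/R$, and $\int u^8$ by $(a^2/R)^4$.

Let $\delta\in(0,1/2)$ be a small absolute constant, fixed at the end of §3, and put $T=1/\delta$. Let $I$ be a compact interval. We call $(F,u,I)$ *normalized* if $E(u)=1$, $0\in I$, and
$$\int_{|x|\ge1}e(0,x)\,dx\le\delta,\tag{N1}$$
$$\int_{B(y,1)}e(t,x)\,dx\le1-\delta\qquad(t\in I,\ y\in\mathbb R^3).\tag{N2}$$

Every triple with $u\ne0$ can be normalized by a translation and (2.9). To see this, note that $\max_{t\in I,\,y}\int_{B(y,R)}e(t)$ is continuous in $R$ and increases from $0$ to $E$. Choose $R$ for which it equals $(1-\delta)E$, and move a maximizing point to the origin.

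The *core* of a normalized triple is
$$\mathcal K=(I\cap[-T,T])\times\overline B(0,T+2).$$

## 3. Covering the complement of the core

Write $x=r\omega$ with $|\omega|=1$. The following density measures the failure of $u$ to be outgoing:
$$\beta=|\nabla u+u_t\omega|^2+F(u)+\frac{u^2}{r^2}+e\,\mathbf 1_{r\le t/2}.$$

**Lemma 3.1.** *If $E(u)=1$ and (N1) holds, then*
$$\int_T^\infty\int_{|x|\le5t}\beta\,dx\,\frac{dt}t\lesssim\delta .$$

*Proof.* Let $w=ru$, $L=\partial_t+\partial_r$ and $\underline L=\partial_t-\partial_r$. Define the following functions of $(t,r)$, with integrals over $S^2$:
$$A_-=\int(Lw)^2,\qquad A_+=\int(\underline Lw)^2,\qquad Z=\int w^2,$$
$$\sigma=\int|\nabla_\omega u|^2+2r^2F(u),\qquad\mu=\frac2r\int|\nabla_\omega u|^2+r^2\big(uF'(u)-2F(u)\big).$$
By (1.2), $\mu\ge2\sigma/r$. By Hardy's inequality, $\int_0^\infty(A_-+A_++\sigma)\,dr\lesssim1$.

The equation reads $L\underline Lw=r^{-2}\Delta_\omega w-rF'(w/r)$. Multiplying by $2Lw$ or $2\underline Lw$ and integrating over $S^2$ gives
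$$\underline LA_-+L\sigma=-\mu,\qquad LA_++\underline L\sigma=\mu.\tag{3.1}$$
At $r=0$ we have $\sigma=0$ and $A_-=A_+\ge0$. Hence, for Lipschitz weights $g\ge h\ge0$, the quantity
$$J(t)=\int_0^\infty g(A_-+\sigma)+h(A_++\sigma)\,dr$$
satisfies
$$J'\le\int_0^\infty A_-\,\underline Lg+A_+\,Lh+\sigma\Big(Lg+\underline Lh-\frac{2(g-h)}r\Big)dr.\tag{3.2}$$

*Step 1: smallness at time $T$.* For $0\le t\le T$, take $g=\min(t+r,2T)$ and $h=(t-r)_+$. Then $\underline Lg=Lh=0$. The coefficient of $\sigma$ in (3.2) vanishes for $r<t$ and is nonpositive for $r>t$. By (N1) and Hardy's inequality,
$$J(T)\le J(0)\lesssim1+T\delta=2.$$
Since $g\ge T$ at time $T$,
$$\int_0^\infty\big(A_-+\sigma+(1-r/T)_+A_+\big)(T,r)\,dr\lesssim\delta.\tag{3.3}$$

*Step 2: the derivative terms.* For $t\ge T$, take $g=3+r/(t+r)$ and $h=(1-2r/t)_+$. Then
$$g-h\ge2,\qquad\underline Lg=-\frac1{t+r},\qquad Lg\le\frac1r.$$
For $r<t/2$ we have $Lh\le-1/t$ and $\underline Lh\le3/(2r)$. Thus (3.2) and (3.3) give
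$$\int_T^\infty\!\!\int_0^\infty\Big(\frac{A_-+\sigma}{t+r}+\frac{A_+}t\mathbf 1_{r<t/2}\Big)dr\,dt\lesssim\delta.\tag{3.4}$$

*Step 3: the zeroth-order term.* Since $w=0$ at $r=0$, integration by parts gives
$$\int_0^{T+1}w^2\,dr\le4\int_0^{T+1}(T+1-r)^2w_r^2\,dr.$$
Using $2w_r=Lw-\underline Lw$ and (3.3), we get $T^{-2}\int_0^{T+1}Z(T,r)\,dr\lesssim\delta$. The energy in $r>T+1$ at time $T$ is at most $\delta$, so Hardy's inequality handles that region. Together,
$$\int_0^\infty\frac{Z(T,r)}{(T+r)^2}\,dr\lesssim\delta.$$
By Cauchy–Schwarz,
$$L\frac Z{(t+r)^2}\le\frac{A_-}{t+r}-\frac{3Z}{(t+r)^3}.$$
Integrating and using (3.4), we obtain
$$\int_T^\infty\!\!\int_0^\infty\frac Z{(t+r)^3}\,dr\,dt\lesssim\delta.\tag{3.5}$$

Finally,
$$r^2\int_{S^2}\beta\lesssim A_-+\sigma+\frac Z{r^2}+A_+\mathbf 1_{r\le t/2}.$$
For $t/2\le r\le5t$, the term $Z/r^2$ is controlled by (3.5). For $r\le t/2$, the one-dimensional Hardy inequality gives $\int_0^{t/2}Z/r^2\lesssim\int_0^{t/2}(A_-+A_+)$. The lemma now follows from (3.4). ∎

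**Proposition 3.2.** *If $\delta$ is small enough and $(F,u,I)$ is normalized, then $(I\times\mathbb R^3)\setminus\mathcal K$ has a cover of cost $O(\delta^{12/11})$.*

*Proof.* Localize at time $0$ with a cutoff that vanishes on $B(0,1)$ and equals $1$ outside $B(0,2)$. By (2.8), (N1) and Hardy's inequality, this solution has energy $O(\delta)$. It covers $\{|x|>|t|+2\}$ at cost $O(\delta^4)$.

By time reversal, it remains to cover the blocks
$$[R,2R]\times\overline B(0,4R),\qquad R=2^kT,\quad k\ge0.$$
Put
$$\varepsilon(k)=2^{-k}\delta+\frac1R\int_R^{2R}\!\!\int_{|x|\le5R}\beta\,dx\,dt.$$
Lemma 3.1 gives $\sum_k\varepsilon(k)\lesssim\delta$. It therefore suffices to cover the $k$th block at cost $O(\varepsilon^{12/11})$, where $\varepsilon=\varepsilon(k)$.

Let $n=\lceil\varepsilon^{-4/11}\rceil$ and $\ell=R/n$. Then $\varepsilon^2\approx n^{-11/2}$, and $n\ge48$ if $\delta$ is small. Divide $[R,2R]$ into $n$ intervals $I_j$ of length $\ell$. By averaging, we can choose $t_j\in I_j$ so that
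$$\varepsilon_j:=\int_{|x|\le5R}\beta(t_j,x)\,dx\quad\text{satisfies}\quad\sum_j\varepsilon_j\le n\varepsilon.$$

*Near the axis.* Localize at time $t_j$ with a cutoff equal to $1$ on $B(0,R/4)$ and supported in $B(0,R/2)$. By (2.8) and the definition of $\beta$, the energy is $O(\varepsilon_j)$. These solutions cover the part of the block with $|x|\le R/8+\ell$, at cost $O((n\varepsilon)^4)=O(n^{-7})$.

*Away from the axis.* Consider $y\in\ell\mathbb Z^3$ with $R/8\le|y|\le4R+\ell$. Let $v_{j,y}$ be the localization at time $t_j$ with a cutoff equal to $1$ on $B(y,2\ell)$, supported in $B_y=B(y,3\ell)$, and with gradient $O(1/\ell)$. It agrees with $u$ on the product of $I_j$ and the cube of side $\ell$ centered at $y$. These solutions cover the rest of the block.

Fix $j$, and put $H_y=\ell^{-2}\int_{B_y}u(t_j)^2$. On $B_y$ we have $R/16\le r\le5R$ and $|\omega-\xi|\lesssim1/n$, where $\xi=y/|y|$. On a spherical cap of area $O(n^{-2})$, Hölder's inequality and the embedding $H^1(S^2)\subset L^{16}(S^2)$ give
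$$\int_{\rm cap}u^2\,d\omega\lesssim n^{-7/4}\int_{S^2}u^2+|\nabla_\omega u|^2\,d\omega.$$
Hence $H_y\lesssim n^{1/4}\varepsilon_j$. By bounded overlap, $\sum_yH_y\lesssim n^2\varepsilon_j$. Thus (2.8) with $\xi=0$ gives
$$\sum_yE(v_{j,y})^2\lesssim1+n^{9/4}\varepsilon_j^2\le1+n^{17/4}\varepsilon^2\lesssim1.$$

For $\xi=y/|y|$, identity (2.5) gives $e-\xi\cdot p\lesssim\beta+n^{-2}e$ on $B_y$. Using (2.8) again,
$$E(v_{j,y})-\xi\cdot P(v_{j,y})\lesssim n^{-2}+n^{1/4}\varepsilon_j.$$
By (2.6),
$$\sum_{j,y}m(v_{j,y})^4\lesssim\sum_j\big(n^{-4}+n^{1/2}\varepsilon_j^2\big)\le n^{-3}+n^{5/2}\varepsilon^2\lesssim n^{-3}\le\varepsilon^{12/11}.\qquad∎$$

Since $12/11>1$, **we can now fix $\delta$ so that the cost in Proposition 3.2 is at most $\delta/8$.** Each mass in that cover is then at most $1/2$.

## 4. Polynomial bounds

**Proposition 4.1.** *Let $\theta=1-\delta/2$. There is an absolute constant $K$ such that*
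$$\varphi_b(M)\le K\varphi_b(\theta M)$$
*for all admissible $F$, $b\ge0$ and $M>0$.*

*Proof.* Consider first a normalized triple. For small $\eta$, choose $\chi$ supported in $B(0,1)$ and equal to $1$ on $B(0,\eta)$, with
$$|\nabla\chi(x)|\le\frac2{|x|\log(1/\eta)}.$$
Localize with $\chi(\cdot-y)$ at a time $s\in I$. By (2.8), (N2) and Hardy's inequality, the energy is at most
$$\Big(\sqrt{1-\delta}+\frac6{\log(1/\eta)}\Big)^2.$$
Fix $\eta$ so that this is at most $\theta$. The core lies in $O((T/\eta)^4)$ diamonds of radius $\eta$ centered in the core. With Proposition 3.2, we obtain a cover of $I\times\mathbb R^3$ whose masses are at most $\theta$ and whose cost is at most an absolute constant $K>1$.

Now let $0<m(u)\le M$. Pass to the rest frame, take any compact interval $I$, and normalize. Undoing the normalization gives a cover of $I\times\mathbb R^3$ with masses at most $\theta M$ and cost at most $Km(u)^4$. Apply (2.7) and let $I$ increase to $\mathbb R$. ∎

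Put $\gamma=\log K/(2\log(1/\theta))$. Iteration gives
$$\varphi_b(M)\le K(1+M^2/M_0^2)^\gamma\,\varphi_b(M_0)\qquad(M,M_0>0).\tag{4.1}$$

**Proof of Theorem 3.** We have $\|F'(u)\|_{L^1L^2}\le\lambda\|u\|_{L^5L^{10}}^5$. If $\lambda E^2$ is small, (2.1) and a continuity argument give $\|u\|_{L^8}\lesssim E^{1/2}$. Applied in the rest frame, this shows $\varphi_0(c_1\lambda^{-1/2})\lesssim1$ for an absolute $c_1>0$. Now use (4.1) and $m\le E$. ∎

For Theorem 1 we need a variant. Suppose (1.4) holds, and put $\kappa=F(1)$. Then $F/s^4$ is nondecreasing and $F/s^6$ is nonincreasing on $(0,\infty)$, so
$$\kappa\min(s^4,s^6)\le F(s)\le\kappa\max(s^4,s^6).\tag{4.2}$$

**Lemma 4.2.** *Under (1.4), $\varphi_1(M)\lesssim(1+\kappa M^2)^\gamma$. Consequently $\varphi_b(M)<\infty$ for all $b,M>0$.*

*Proof.* If $\kappa=0$, the equation is linear. Otherwise, by (4.1) and passage to the rest frame, it suffices to show that $\int_{\{|u|>1\}}u^8\lesssim E^4$ when $\kappa E^2$ is small. We treat $t\ge0$.

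Let $z$ solve $\Box z=-F'(u)\mathbf 1_{|u|\le1}$ with zero data. For $|s|\le1$, (1.4) and (4.2) give
$$|F'(s)|\le6\min\big(\kappa,\ \kappa^{1/4}F(s)^{3/4}\big).$$
The energy identity on a backward light cone gives
$$\int_{|y|\le t}F\big(u(t-|y|,x+y)\big)\,dy\le E.$$
As in [T1], we insert this in Kirchhoff's formula. Splitting at $|y|=R$ and using Hölder's inequality,
$$|z(t,x)|\le\int_{|y|\le t}\frac{|\Box z|(t-|y|,x+y)}{4\pi|y|}\,dy\lesssim\kappa R^2+\kappa^{1/4}E^{3/4}R^{-1/4}.$$
With $R=(E/\kappa)^{1/3}$, the right side is $2(\kappa E^2)^{1/3}$. Hence $|z|\le1/2$ when $\kappa E^2$ is small.

Put $U=u-z$. Where $|u|>1$ we have $|u|\le2|U|$. Therefore
$$|\Box U|=|F'(u)|\mathbf 1_{|u|>1}\lesssim\kappa|U|^5.$$
By (2.1) and continuity, $\|U\|_{L^8}\lesssim E^{1/2}$, which gives the required bound. The last assertion follows by rescaling the amplitude. ∎

## 5. The core at strong coupling

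**Proposition 5.1.** *There is an absolute constant $\kappa_*$ with the following property. If $(F,u,I)$ is normalized, (1.4) holds, and $F(1)\ge\kappa_*$, then the core has a cover of cost at most $1-\delta/4$.*

It suffices to take normalized triples $(F_n,u_n,I_n)$ satisfying (1.4), with $F_n(1)\to\infty$, and to construct such covers along a subsequence.

### 5.1 The limiting tensor

By (4.2), $\int\min(u_n^4,u_n^6)\,dx\le1/F_n(1)$. Hence, for every ball $B$,
$$\sup_t\|u_n(t)\|_{L^2(B)}\to0.\tag{5.1}$$

We have $|p_n|\le e_n$ and $|\Sigma_n|\lesssim e_n$. By (2.3) and Arzelà–Ascoli, along a subsequence $(e_n,p_n)(t)$ converges to a measure $\mathbf P_t=(e_t,p_t)$. The convergence is against $C_c(\mathbb R^3)$, locally uniformly in $t$. The limit is weakly continuous in $t$ and takes values in $\mathcal C$, and $e_t(\mathbb R^3)\le1$.

We may also assume that $\Sigma_n$ converges weakly as a spacetime measure. Write the spacetime limits as
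$$e=e_t\,dt,\qquad p=\nu\,e,\qquad\Sigma=S\,e,$$
with $|\nu|\le1$ and $S$ bounded. They satisfy (2.3) and (2.4).

They also satisfy, $e$-almost everywhere,
$$S-\nu\otimes\nu\ge0,\qquad\operatorname{tr}S\ge1.\tag{5.2}$$
To prove this, note that any solution obeys $\frac12\Box(u^2)=u_t^2-|\nabla u|^2-uF'(u)$. By (1.2),
$$\operatorname{tr}\Sigma-e=u_t^2-|\nabla u|^2-4F(u)\ge\tfrac12\Box(u^2).$$
By (5.1), $\Box(u_n^2)\to0$ in distributions. This gives the trace bound.

Next, for a constant vector $V$ and any solution,
$$(V^0)^2e-2V^0V'\cdot p+V'\cdot\Sigma V'=(V^0u_t+V'\cdot\nabla u)^2-\langle V,V\rangle\big(\tfrac12u_t^2-\tfrac12|\nabla u|^2-F(u)\big).$$
If $\langle V,V\rangle\ge0$, the left side is nonnegative by (2.4). If $\langle V,V\rangle<0$, the right side is at least $\frac14|\langle V,V\rangle|\,\Box(u^2)$. The limiting quadratic form is therefore nonnegative for every $V$, which gives $S\ge\nu\otimes\nu$.

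For $\epsilon>0$, let $\zeta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,-2\epsilon]$ and to $1$ on $[-\epsilon,\infty)$. For constant $V\in\mathcal C$, test $\partial_t\rho_V+\operatorname{div}j_V=0$ against $\zeta(r+|t-s|-|x-y|)$. Using (2.4) and letting $\epsilon\to0$, we get
$$\mathbf P_s\big(\overline B(y,r)\big)\preceq\mathbf P_t\big(\overline B(y,r+|t-s|)\big)\qquad(r\ge0).\tag{5.3}$$
In particular, $\mathbf P=\mathbf P_t(\mathbb R^3)$ is independent of $t$, and $\mathfrak m(\mathbf P)\le1$.

For $X=(s,y)$ and $r\ge0$, define
$$m_r(X)=\mathfrak m\big(\mathbf P_s(\overline B(y,r))\big).$$
By (5.3) and continuity of measures from above,
$$X_k\to X,\ r_k\to0\quad\Longrightarrow\quad\limsup_k m_{r_k}(X_k)\le m_0(X).\tag{5.4}$$

### 5.2 Two mass inequalities

**Lemma 5.2.** *There is an absolute constant $C_2$ such that*
$$\sum_{X\in\mathbb R^{1+3}}m_0(X)^2\le\sqrt2,\qquad\sum_{X\in\ell\mathbb Z^4}m_{3\ell}(X)^2\le C_2\quad(\ell>0).$$

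*Proof.* Let $0<d<d'$. Consider the convex function equal to $|z|^2/(2d')$ for $|z|\le d'$ and to $|z|-d'/2$ otherwise. Convolve it twice with an even mollifier of small support, and call the result $\phi$. Then $\phi$ is even and convex, $|\nabla\phi|\le1$, and $D^2\phi=\mathrm{Id}/d'$ for $|z|\le d$.

Put
$$\mathcal M(t)=\iint\nabla\phi(x-y)\cdot dp_t(x)\,de_t(y).$$
Write $\nu_x=\nu(t,x)$, and similarly for $S$. Symmetrization and Cauchy–Schwarz give
$$|\mathcal M|\le\tfrac12\Big(\iint|\nu_x-\nu_y|^2\,de_t\,de_t\Big)^{1/2}\le\frac{\sqrt2}2.$$
The last step uses that the double integral equals $2e_t(\mathbb R^3)\int|\nu|^2de_t-2|p_t(\mathbb R^3)|^2$.

Applying the spatially mollified form of (2.3) and symmetrizing, we find that $\mathcal M$ is Lipschitz, with
$$\mathcal M'=\tfrac12\iint D^2\phi(x-y):\big[S_x+S_y-\nu_x\otimes\nu_y-\nu_y\otimes\nu_x\big]\,de_t\,de_t.$$
By (5.2), the bracket is positive semidefinite and has trace at least $2(1-\nu_x\cdot\nu_y)$. Integrate in time and let $d'\downarrow d$:
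$$\frac1d\int_{\mathbb R}\iint_{|x-y|\le d}(1-\nu_x\cdot\nu_y)\,de_t\,de_t\,dt\le\sqrt2.\tag{5.5}$$
The integrand is nonnegative, and its integral over $B\times B$ at time $t$ is $\mathfrak m(\mathbf P_t(B))^2$.

Take finitely many distinct points $X_i=(t_i,x_i)$. For small $d$, the cylinders $\{|t-t_i|\le d/2,\ |x-x_i|\le d/2\}$ are disjoint. By (5.3), the $i$th cylinder contributes at least $m_0(X_i)^2$ to the left side of (5.5). This proves the first inequality.

For the second, take $d=8\ell$. The cylinders $\{|t-s|\le\ell/2,\ |x-y|\le4\ell\}$, for $X=(s,y)\in\ell\mathbb Z^4$, have bounded overlap. By (5.3), each contributes at least $m_{3\ell}(X)^2/8$. ∎

**Lemma 5.3.** *If $X_1\ne X_2$, then $m_0(X_1)^2+m_0(X_2)^2\le1$.*

*Proof.* Write $X_i=(t_i,x_i)$ with $t_1\le t_2$. Put
$$P_i=\mathbf P_{t_i}(\{x_i\}),\qquad Q=P_1+P_2-\mathbf P.$$
We first show that $Q$ is not in the interior of $\mathcal C$.

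If $X_2-X_1\notin\mathcal C$, then $x_2\notin\overline B(x_1,t_2-t_1)$. By (5.3), $P_1+P_2\preceq\mathbf P$, and the claim holds.

Suppose that $X_2-X_1\in\mathcal C$. On the slab $t_1\le t\le t_2$, define the smooth functions
$$\chi=\zeta(t-t_1-|x-x_1|),\qquad\psi=\zeta(t_2-t-|x-x_2|).$$
Both equal $1$ at $X_1$ and at $X_2$. Also $\chi_t=|\nabla\chi|$ and $\psi_t=-|\nabla\psi|$.

Let $Y_1=X_1-(2\epsilon,0)$, $Y_2=X_2+(2\epsilon,0)$ and $X=(t,x)$. Then $X-Y_1\in\mathcal C$ on $\operatorname{supp}\chi$, and $Y_2-X\in\mathcal C$ on $\operatorname{supp}\psi$. The vector field
$$W=\chi\,(X-Y_1)+(1-\chi)(Y_2-Y_1)=(Y_2-Y_1)-\chi\,(Y_2-X)$$
therefore takes values in $\mathcal C$. By (2.3),
$$\begin{aligned}\partial_t(\psi\rho_W)+\operatorname{div}(\psi j_W)={}&\big(\psi_t\rho_W+\nabla\psi\cdot j_W\big)\\&-\psi\big(\chi_t\,\rho_{Y_2-X}+\nabla\chi\cdot j_{Y_2-X}\big)\\&+\psi\chi\,(e-\operatorname{tr}\Sigma).\end{aligned}$$
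The first two lines are nonpositive by (2.4), and the third is nonpositive by (5.2). Thus the continuous function $G(t)=\int\psi\,\langle W,d\mathbf P_t\rangle$ is nonincreasing. It follows that
$$\langle X_2-Y_1,P_2\rangle\le G(t_2)\le G(t_1)\le\langle Y_2-Y_1,\mathbf P\rangle-\langle Y_2-X_1,P_1\rangle.$$
Letting $\epsilon\to0$ gives $\langle X_2-X_1,Q\rangle\le0$. Since $X_2-X_1\in\mathcal C\setminus\{0\}$, the claim follows.

Hence either $-Q\in\mathcal C$ or $\langle Q,Q\rangle\le0$. In the first case,
$$\mathfrak m(P_1)^2+\mathfrak m(P_2)^2\le\mathfrak m(P_1+P_2)^2\le\mathfrak m(\mathbf P)^2\le1.$$
In the second case, since $\mathbf P-P_i\in\mathcal C$,
$$\mathfrak m(\mathbf P)^2-\mathfrak m(P_1)^2-\mathfrak m(P_2)^2=2\langle\mathbf P-P_1,\mathbf P-P_2\rangle-\langle Q,Q\rangle\ge0.\qquad∎$$

### 5.3 Proof of Proposition 5.1

Pass to a subsequence along which the endpoints of $I_n\cap[-T,T]$ converge. The cores $\mathcal K_n$ then converge to a compact set $\mathcal K_\infty$. By (N2) and the uniform convergence in time, $e_t(\{x\})\le1-\delta$ for $(t,x)\in\mathcal K_\infty$.

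List the nonzero values $m_0(X)^2$, $X\in\mathcal K_\infty$, with multiplicity, as $a_1\ge a_2\ge\cdots$. Then $a_1\le1-\delta$. Lemmas 5.2 and 5.3 give $\sum a_i\le\sqrt2$ and $a_i\le1-a_1$ for $i\ge2$.

If $a_1\le1/2$, then $\sum a_i^2\le\sqrt2/2$. If $a_1>1/2$, then $\sum_{i\ge2}a_i\le1$, so
$$\sum a_i^2\le a_1^2+(1-a_1)=1-a_1(1-a_1).$$
In either case,
$$\sum_{X\in\mathcal K_\infty}m_0(X)^4\le1-\delta/2.\tag{5.6}$$

Choose $\eta>0$ with $C_2\eta^2\le\delta/16$. Only finitely many points $X_i\in\mathcal K_\infty$ have $m_0(X_i)\ge\eta$. By (5.4) and (5.6), we can choose $r>0$ with
$$\sum_i m_{3r}(X_i)^4\le1-\delta/2+\delta/16.$$

On the compact set $\mathcal K'=\mathcal K_\infty\setminus\bigcup_iD(X_i,2r)$ we have $m_0<\eta$. The diamonds $D(X,2\ell)$, $X\in\ell\mathbb Z^4$, fill spacetime. By (5.4) and compactness, for small $\ell$ each of them that meets $\mathcal K'$ has $m_{3\ell}(X)\le\eta$. For these diamonds, Lemma 5.2 gives
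$$\sum m_{3\ell}(X)^4\le C_2\eta^2\le\delta/16.$$

We now have finitely many open diamonds $D(X_\alpha,2r_\alpha)$ whose union contains $\mathcal K_\infty$, with
$$\sum_\alpha m_{3r_\alpha}(X_\alpha)^4\le1-3\delta/8.$$
Their union also contains $\mathcal K_n$ for large $n$.

For $X_\alpha=(s,y)$, fix a cutoff equal to $1$ on $B(y,2r_\alpha)$ and supported in $\overline B=\overline B(y,3r_\alpha)$. Let $v_{n,\alpha}$ be the corresponding localization of $u_n$ at time $s$. By (5.1), the last term in (2.8) tends to zero. The measures $e_n-\xi\cdot p_n$ are nonnegative and $\overline B$ is compact, so for each $|\xi|<1$,
$$\limsup_n\big(E(v_{n,\alpha})-\xi\cdot P(v_{n,\alpha})\big)\le(e_s-\xi\cdot p_s)(\overline B).$$
By (2.2), $\limsup_n m(v_{n,\alpha})\le m_{3r_\alpha}(X_\alpha)$. For large $n$, these solutions cover $\mathcal K_n$ at cost at most $1-\delta/4$. ∎

## 6. Proof of Theorem 1

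Let $F$ be admissible and satisfy (1.4). Fix $b,M>0$. By Lemma 4.2, $\Phi=\varphi_b(M)$ is finite.

Let $0<m(u)\le M$. Pass to the rest frame, take a compact interval $I$, and let $(\tilde F,\tilde u,\tilde I)$ be the normalized triple. Each cover used below has normalized cost less than $1$. Its masses are therefore at most $M$ in the original variables, and (2.7) applies.

If $\tilde F(1)\ge\kappa_*$, Propositions 3.2 and 5.1 give a cover of total cost at most $1-\delta/8$. Hence
$$m(u)^{-4}\int_{(I\times\mathbb R^3)\cap\{|u|>b\}}u^8\le(1-\delta/8)\,\Phi.\tag{6.1}$$

If $\tilde F(1)<\kappa_*$, we bound the core directly. Splitting at $|\tilde u|=1$ and applying Lemma 4.2 to $\tilde F$ gives
$$\int_{\mathcal K}\tilde u^8\le|\mathcal K|+C(1+\kappa_*)^\gamma\le K_1,$$
with $K_1$ absolute. By Proposition 3.2, the left side of (6.1) is then at most $K_1+\delta\Phi/8$.

Let $I$ increase to $\mathbb R$ and take the supremum over $u$. We obtain
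$$\Phi\le K_1+(1-\delta/8)\Phi,\qquad\text{so}\qquad\Phi\le8K_1/\delta.$$
This bound does not depend on $F$, $M$ or $b$. Letting $b\downarrow0$ proves (1.3) for classical solutions.

For $q=5$, the general case follows by approximating the data and using Fatou's lemma.

For $3\le q<5$, define $F_\epsilon$ by $F_\epsilon(0)=0$ and $F_\epsilon'(s)=s^3(\epsilon^2+s^2)^{(q-3)/2}$. Since $3\le sF_\epsilon''/F_\epsilon'\le5$, this potential is admissible and satisfies (1.4). Fix $C_c^\infty$ data. As $\epsilon\to0$, the energies converge and the momenta are unchanged. By the energy bound, a subsequence of the solutions converges locally in $L^r$, for every $r<6$, to the unique finite-energy solution for the power $q$. Fatou's lemma gives (1.3). General data in $(\dot H^1\cap L^{q+1})\times L^2$ follow by density and the same compactness argument. ∎

## 7. Proofs of Corollary 2 and Theorem 4

**Lemma 7.1.** *Let $F\ge0$, and let $u$ be a smooth solution on $[0,\tau]$ with compactly supported data. Suppose $|F'(u)|\le\lambda|u|^5$ and $|F''(u)|\le\lambda u^4$. Put*
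$$k=1+(\lambda E)^4\|u\|^8_{L^8([0,\tau]\times\mathbb R^3)}.$$
*Then, on $[0,\tau]$,*
$$\|u\|_{L^4L^{12}}\lesssim k^{1/4}E^{1/2},\qquad\|\nabla\nabla_{t,x}u\|_{L^\infty L^2}\le e^{Ck}\|\nabla\nabla_{t,x}u(0)\|_2.$$

*Proof.* Divide $[0,\tau]$ into $O(k)$ intervals on each of which $\lambda E\|u\|_{L^8}^2$ is at most a small absolute constant. Hölder's inequality gives
$$\|u^4v\|_{L^1L^2}\le\|u\|_{L^8}^2\|u\|_{L^4L^{12}}^2\|v\|_{L^4L^{12}}.$$
Take $v=u$. Then (2.1) and continuity give $\|u\|_{L^4L^{12}}\lesssim E^{1/2}$ on each interval.

Next apply (2.1) to $\nabla u$ and take $v=\nabla u$. The nonlinear term can be absorbed, so $\|\nabla\nabla_{t,x}u\|_2$ grows by at most an absolute factor on each interval. ∎

**Proof of Corollary 2.** Take $\lambda=5$. Theorem 1 gives $k\lesssim1+E^8$, and Lemma 7.1 gives both bounds for classical solutions. The first extends to finite-energy solutions by approximation. ∎

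**Proof of Theorem 4.** By finite propagation speed and time reversal, it suffices to consider $C_c^\infty$ data and $t\ge0$. The smooth solution continues as long as it stays bounded.

For $\tau$ in its interval of existence, put
$$N=2+\sup_{0\le t\le\tau}\|\nabla\nabla_{t,x}u(t)\|_2.$$
Sobolev embedding and energy conservation give $|u|\le a:=C_EN$ on $[0,\tau]$, where $C_E\ge1$ depends only on $E$.

We modify the nonlinearity above the level $a$. Let $h(s)=s^2\log^c(2+s^2)$. Let $0\le\chi\le1$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
$$F_a(0)=0,\qquad F_a'(s)=s^3\int_0^s\chi(y/a)\,h'(y)\,dy.$$
The ratio $F_a'(s)/s^3$ is nonnegative and nondecreasing in $|s|$, so (1.2) holds. It is constant for $|s|\ge2a$, so global smooth solutions exist by [J]. Thus $F_a$ is admissible.

With $\lambda=10\log^c(2+4a^2)$, we have $|F_a'(s)|\le\lambda|s|^5$ for all $s$, and $|F_a''(s)|\le\lambda s^4$ for $|s|\le a$.

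On $[0,\tau]$, $u$ coincides with the solution for $F_a$ with the same data, and the two energies agree. Theorem 3 and Lemma 7.1 give
$$\log N\le C'(1+\lambda^{4+\gamma})\le C''\big(1+(\log N)^{c(4+\gamma)}\big),$$
where $C'$ and $C''$ depend only on the data. Since $c(4+\gamma)<1$, this bounds $N$ independently of $\tau$. The solution is therefore global and bounded.

Hence $\lambda$ is bounded independently of $\tau$, and the same estimates give $u\in L^8\cap L^4_tL^{12}_x$ globally. The nonlinearity then lies in $L^1_tL^2_x$, and Duhamel's formula gives scattering. ∎

## References

[BG] H. Bahouri, P. Gérard, *High frequency approximation of solutions to critical nonlinear wave equations*, Amer. J. Math. 121 (1999).

[B] J. Bourgain, *Global wellposedness of defocusing critical nonlinear Schrödinger equation in the radial case*, J. Amer. Math. Soc. 12 (1999).

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Global existence and scattering for rough solutions of a nonlinear Schrödinger equation on $\mathbb R^3$*, Comm. Pure Appl. Math. 57 (2004).

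[DR] M. Dafermos, I. Rodnianski, *A new physical-space approach to decay for the wave equation with applications to black hole spacetimes*, XVIth International Congress on Mathematical Physics (2010).

[D] B. Dodson, *Spacetime integral bounds for the energy-critical nonlinear wave equation*, arXiv:2010.07771.

[DM] T. Duyckaerts, F. Merle, *Scattering norm estimate near the threshold for energy-critical focusing semilinear wave equation*, arXiv:0807.2916.

[GSV] J. Ginibre, A. Soffer, G. Velo, *The global Cauchy problem for the critical non-linear wave equation*, J. Funct. Anal. 110 (1992).

[GV1] J. Ginibre, G. Velo, *The global Cauchy problem for the non linear Klein–Gordon equation*, Math. Z. 189 (1985).

[GV2] J. Ginibre, G. Velo, *Generalized Strichartz inequalities for the wave equation*, J. Funct. Anal. 133 (1995).

[G] M. Grillakis, *Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity*, Ann. of Math. 132 (1990).

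[J] K. Jörgens, *Das Anfangswertproblem im Großen für eine Klasse nichtlinearer Wellengleichungen*, Math. Z. 77 (1961).

[KM] C. Kenig, F. Merle, *Global well-posedness, scattering and blow-up for the energy-critical focusing non-linear wave equation*, Acta Math. 201 (2008).

[N] K. Nakanishi, *Scattering theory for the nonlinear Klein–Gordon equation with Sobolev critical power*, Int. Math. Res. Not. (1999).

[R] T. Roy, *Global existence of smooth solutions of a 3D loglog energy-supercritical wave equation*, Anal. PDE 2 (2009).

[Se] D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, arXiv:1705.00331.

[SS] J. Shatah, M. Struwe, *Well-posedness in the energy space for semilinear wave equations with critical growth*, Int. Math. Res. Not. (1994).

[Sh] R. Shen, *Inward/outward energy theory of non-radial solutions to 3D semi-linear wave equation*, arXiv:1910.09805.

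[T1] T. Tao, *Spacetime bounds for the energy-critical nonlinear wave equation in three spatial dimensions*, Dyn. Partial Differ. Equ. 3 (2006); arXiv:math/0601164.

[T2] T. Tao, *Global regularity for a logarithmically supercritical defocusing nonlinear wave equation for spherically symmetric data*, arXiv:math/0606145.

[Y] S. Yang, *Global behaviors of defocusing semilinear wave equations*, arXiv:1908.00606.
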